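\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

\begin{document}

\title[Cubes containing injective spaces]{The size of the cubes containing finite-dimensional injective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

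\begin{abstract}
We study how large $k$ must be for an $n$-dimensional space with bounded projection constant to embed into $\ell_\infty^k$ with bounded distortion. We prove that $k=n^{1+\delta}$ suffices for every $\delta>0$, and we construct spaces with projection constant at most $49$ for which $k=n^{1+o(1)}$ does not suffice. Thus the finite-dimensional $\mathcal P_\lambda$ problem has a negative answer even when the cube may be enlarged by a subpolynomial factor, and Talagrand's embedding theorem for subspaces of $L_1$ has no complemented analogue.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and organisation}

The \emph{projection constant} $\lambda(Y)$ of a finite-dimensional Banach space $Y$ is the least $\lambda$ such that $Y$ is $\lambda$-complemented in every Banach space containing it. By a theorem of Nachbin \cite{Nachbin}, the real spaces with $\lambda(Y)=1$ are the cubes $\ell_\infty^n$, that is, the spaces $C(K)$ with $K$ finite. The \emph{finite-dimensional $\mathcal P_\lambda$ problem} asks whether the Banach--Mazur distance $d(Y,\ell_\infty^{\dim Y})$ is bounded by a function of $\lambda(Y)$. It is the local form of the complemented subspace problem for $C(K)$-spaces and, by duality, for $L_1$. We refer to \cite{JS} for background.

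Zippin \cite{Zippin} answered the problem positively for $\lambda(Y)$ close to $1$. Linear estimates in that range are the subject of the recent papers \cite{DL,Stability}; see also Kitaev \cite{Kitaev}. For general $\lambda$, Bourgain \cite{Bourgain} proved that $Y$ contains a well-isomorphic copy of a cube of proportional dimension.

In infinite dimensions, a complemented subspace is usually identified in two steps: it contains the model space as a complemented subspace, and it is contained in the model space as a complemented subspace. This is the scheme of Pe\l czy\'nski's decomposition method \cite{Pelczynski}, and it underlies most proofs of primariness, including Acuaviva's for the spaces $\ell_p(C(K))$ \cite{Acuaviva}. There the second step comes for free. In finite dimensions, Bourgain's theorem supplies the first step, and the second becomes a question: how large a cube is needed to contain $Y$? For real spaces, this asks how many facets a polytope must have in order to approximate the unit ball of $Y$ up to a constant factor.

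One might expect a nearly linear answer, even if the $\mathcal P_\lambda$ problem itself fails. Indeed, $Y^*$ is well-isomorphic to a subspace of $L_1$, and Talagrand \cite{Talagrand} proved that every $n$-dimensional subspace of $L_1$ embeds into $\ell_1^{k}$ with distortion $2$ and $k=O(n\log n)$. Our main result shows that the loss is in fact polynomial. The scalars may be real or complex throughout.

\begin{theorem}\label{th:lower}
There is $c>0$ such that, for every $n\geq2$, some $n$-dimensional space $Y_n$ with $\lambda(Y_n)\leq49$ has the following property. For every $k\geq n$, each linear embedding of $Y_n$ into $\ell_\infty^k$ has distortion at least
\begin{equation*}
    c\left(\frac{\log n}{\log(2k/n)}\right)^{c}.
\end{equation*}
Moreover, $Y_n\oplus_\infty\ell_\infty^m$ is $540$-isomorphic to $\ell_\infty^{n+m}$ for some $m$.
\end{theorem}

Thus an embedding with distortion $D$ requires $k\geq\frac12n^{1+\delta}$, where $\delta=(c/D)^{1/c}$. Our second result shows that the exponent $\delta$ has to depend on $D$.

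\begin{theorem}\label{th:upper}
There is an absolute constant $C$ with the following property. Let $\lambda\geq1$ and $0<\delta\leq1$, and let $n$ be sufficiently large in terms of $\lambda$ and $\delta$. Then every $n$-dimensional space $Y$ with $\lambda(Y)\leq\lambda$ embeds into $\ell_\infty^k$, for some $k\leq n^{1+\delta}$, with distortion at most $(2\lambda)^{C/\delta}$.
\end{theorem}

Together, these theorems answer the question at the level of exponents. We record the case $k=n$ and the dual formulation.

\begin{corollary}\label{cor:main}
\begin{enumerate}[label=(\alph*)]
\item The spaces $Y_n$ satisfy $d(Y_n,\ell_\infty^n)\geq c(\log n)^c$, although each becomes uniformly isomorphic to a cube after a cube is added to it.
\item There are $49$-complemented subspaces $X_n$ of $\ell_1$, with $\dim X_n=n$, whose identities do not factor with bounded constants through $\ell_1^{k_n}$ whenever $k_n=n^{1+o(1)}$.
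\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{th:lower} takes place in $\ell_1$. We start from a doubly stochastic matrix whose rank is much smaller than the dimension needed to factor it through an $\ell_1$-space with constant close to $1$. We amplify this gap by repeating three operations: taking a Ces\`aro mean, tensoring with the initial matrix, and placing the result at the vertices of a graph of large girth. Each round adds to the rank gap while losing only an absolute constant factor. The Ces\`aro means make consecutive matrices compatible, and this allows us to assemble arbitrarily many rounds into one projection of norm at most $49$.

Several ingredients are adapted from other settings. Our obstruction to factorisation is a variant of the rectangle bounds for non-negative rank \cite{Yannakakis,FMPTW} and of Wyner's common information \cite{Wyner,BP}. The initial matrix uses the index function, and its analysis uses the fixing of heavy coordinates, both taken from lifting theorems in communication complexity \cite{RM,GLMWZ}. The splitting of paths at a vertex is in the spirit of Haagerup's inequality \cite{Haagerup}. The projection is modelled on the representation of a Besov space as a retract of $\ell_1(L_1)$ \cite[Chapter~6]{BL}.

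\subsubsection*{Organisation.}
Section~\ref{sec:notation} fixes the notation and states the results that we quote. Section~\ref{sec:kappa} introduces the obstruction to factorisation and estimates it for the initial matrix. Section~\ref{sec:girth} treats graphs of large girth, and Section~\ref{sec:chain} constructs the projections. Section~\ref{sec:sampling} contains the sampling argument for the upper bound. The main theorems are proved in Section~\ref{sec:main}.

\section{Notation and preliminary results}\label{sec:notation}

\subsection{Definitions and basic notation}

We write $[d]=\{1,\dots,d\}$, and logarithms are natural. The \emph{distortion} of a linear embedding $J$ is $\norm{J}\norm{J^{-1}}$. An operator \emph{factors through} a space $E$ \emph{with constant} $C$ if it equals $BA$, where $A$ maps into $E$, $B$ is defined on $E$, and $\norm A\norm B\leq C$.

We use two standard facts. If $\lambda(Y)\leq\lambda$, then operators into $Y$ extend to any larger domain, with the norm multiplied by at most $\lambda$. If $X$ is $\lambda$-complemented in $\ell_1^N$, then $\lambda(X^*)\leq\lambda$.

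Unless stated otherwise, matrices act between $\ell_1$-spaces. Hence $\norm A$ is the largest $\ell_1$-norm of a column of $A$, and $\norm{A\otimes B}=\norm A\norm B$. We write $I_d$ for the $d\times d$ identity matrix and $|A|$ for the entrywise absolute value of $A$. Probability vectors are identified with measures.

We shall repeatedly use H\"older's inequality in the form
\begin{equation}\label{eq:holder}
    \sum_i a_i^\theta b_i^{1-\theta}\leq\Big(\sum_i a_i\Big)^\theta\Big(\sum_i b_i\Big)^{1-\theta}
    \qquad(a_i,b_i\geq0,\ 0<\theta<1).
\end{equation}

\subsection{Background results}

Besides Auerbach's lemma and Bernstein's inequality, we need the following two theorems.

\begin{theorem}[Bonami \cite{Bonami}]\label{th:bonami}
If $f$ is a real multilinear polynomial of degree at most $d$ in independent uniform signs, then $\norm f_q\leq(q-1)^{d/2}\norm f_2$ for every $q\geq2$.
\end{theorem}

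\begin{theorem}[Erd\H os--Sachs \cite{ES}]\label{th:ES}
For all integers $q\geq2$ and $g\geq3$, there is a $q$-regular simple graph of girth at least $g$ with at most $4q^{g-1}$ vertices.
\end{theorem}

\section{An obstruction to factorisation}\label{sec:kappa}

\subsection{The rectangle parameter}

Fix $0<\theta\leq1/6$. Its value will be specified in Proposition~\ref{prop:gadget}.

\begin{definition}
For a finite non-negative matrix $S$, define $\kappa(S)\geq0$ by
\begin{equation*}
    \kappa(S)^\theta=\max_{u,w}\sum_{i,j}S(i,j)^\theta(u_iw_j)^{1-\theta},
\end{equation*}
where $u$ and $w$ range over the probability vectors on the rows and on the columns, respectively.
\end{definition}

By homogeneity, for arbitrary non-negative $u$ and $w$ the sum is at most $\kappa(S)^\theta(\norm u_1\norm w_1)^{1-\theta}$.

\begin{lemma}\label{lmm:tensor}
We have $\kappa(I_d)=1$ and $\kappa(S\otimes T)\leq\kappa(S)\kappa(T)$.
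\end{lemma}

\begin{proof}
For probability vectors, $\sum_i(u_iw_i)^{1-\theta}\leq\sum_i(u_iw_i)^{1/2}\leq1$, with equality for a common point mass. This proves the first assertion.

Let $u=(u_{ik})$ and $w=(w_{jl})$ be probability vectors, with first marginals $\bar u$ and $\bar w$. Summing first over $k$ and $l$ gives
\begin{equation*}
    \sum_{i,j,k,l}S(i,j)^\theta T(k,l)^\theta(u_{ik}w_{jl})^{1-\theta}
    \leq\kappa(T)^\theta\sum_{i,j}S(i,j)^\theta(\bar u_i\bar w_j)^{1-\theta},
\end{equation*}
and the last sum is at most $\kappa(S)^\theta$.
\end{proof}

Although $\kappa$ is defined in terms of non-negative vectors, it controls factorisations with arbitrary coefficients.

\begin{lemma}[Lower bound for factorisations]\label{lmm:obstruction}
Let $S$ be a doubly stochastic $N\times N$ matrix. Suppose that $\norm{S-S'}\leq1/2$, where $S'$ factors through $\ell_1^k$ with constant $C\geq1$. Then
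\begin{equation*}
    2C\geq\left(\frac{N}{k\,\kappa(S)}\right)^\theta.
\end{equation*}
\end{lemma}

\begin{proof}
Write $S'=BA$ with $\norm A\norm B\leq C$, and put $F=|B||A|$. Let $u^s$ be the $s$-th column of $|B|$ and $w^s$ the $s$-th row of $|A|$. Then
\begin{equation*}
    F(i,j)=\sum_{s=1}^ku^s_iw^s_j\qquad\text{and}\qquad\sum_{s=1}^k\norm{u^s}_1\norm{w^s}_1\leq CN.
\end{equation*}
Entrywise, $S-|S-S'|\leq\min(S,F)\leq S^\theta F^{1-\theta}$. Sum over all entries, and use the subadditivity of $x\mapsto x^{1-\theta}$ followed by \eqref{eq:holder}. This gives
\begin{equation*}
    \frac N2\leq\kappa(S)^\theta\sum_{s=1}^k(\norm{u^s}_1\norm{w^s}_1)^{1-\theta}\leq\kappa(S)^\theta k^\theta(CN)^{1-\theta}.
\end{equation*}
Since $C^{1-\theta}\leq C$, the result follows.
\end{proof}

\subsection{The initial matrix}

Let $h$ be a large integer. Put $\cX=([h]\times\{-1,1\})^6$, and write the coordinates of $x\in\cX$ as $x_i=(a_i,\varepsilon_i)$.

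We also need a finite set $\cY$, with the uniform probability, carrying signs $y_{i,a}$, $(i,a)\in[6]\times[h]$, any $480$ of which are independent and uniform. To obtain it, take a field of characteristic $2$ with between $6h$ and $12h$ elements, and let $\cY$ consist of the polynomials of degree less than $480$ over it. The signs are obtained by evaluating at $6h$ distinct points and applying a non-trivial additive character. In particular, $|\cY|\leq(12h)^{480}$.

For $(x,y)\in\cX\times\cY$, set
\begin{equation*}
    z_i=\varepsilon_iy_{i,a_i},\qquad g(x,y)=\frac16\Big(\sum_{i=1}^6z_i\Big)^2=1+\frac13\sum_{i<j}z_iz_j.
\end{equation*}
The mean of $g$ in either variable, with the other one fixed, equals $1$.

\begin{lemma}[Abundance of zeros]\label{lmm:zeros}
Let $h$ be sufficiently large. Let $u$ and $w$ be probability measures on $\cX$ and $\cY$ whose densities with respect to the uniform probabilities are at most $2h^3$. Then $(u\otimes w)\{g=0\}\geq1/64$.
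\end{lemma}

\begin{proof}
Call a set $A\subseteq\cX$ with $u(A)>0$ \emph{spread} if there is $F\subseteq[6]$, with $|F|\leq3$, such that $x_i$ is constant on $A$ for $i\in F$, while
\begin{equation*}
    u(x_i=\xi\mid A)\leq h^{-1/8}\qquad\text{for all }i\notin F\text{ and all }\xi.
\end{equation*}
Every set of $u$-measure at least $1/2$ contains a spread set. Otherwise, we could fix four coordinates in succession, retaining each time a proportion greater than $h^{-1/8}$ of the measure. The resulting set would have measure greater than $h^{-1/2}/2$, whereas the density bound limits its measure to $2h^3(2h)^{-4}=1/(8h)$.

Consequently, there are disjoint spread sets of total measure at least $1/2$. It is enough to prove that $(u(\cdot\mid A)\otimes w)\{g=0\}\geq1/32$ for each spread set $A$.

Fix such an $A$, with its set $F$. For non-empty $I\subseteq[6]\setminus F$, put
\begin{equation*}
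    f_I(y)=\E_{x\sim u(\cdot\mid A)}\prod_{i\in I}z_i=\sum_{a\in[h]^I}c_a\prod_{i\in I}y_{i,a_i}.
\end{equation*}
Here $|c_a|$ is at most the conditional probability that $(a_i)_{i\in I}$ takes the value $a$. Hence $\sum|c_a|\leq1$ and $\max|c_a|\leq2h^{-1/8}$, so $\sum c_a^2\leq2h^{-1/8}$. The polynomial $f_I^{80}$ has degree at most $480$, so its mean on $\cY$ is the same as for independent signs. By Theorem~\ref{th:bonami},
\begin{equation*}
    \E_{\cY}f_I^{80}\leq79^{240}(2h^{-1/8})^{40}=O(h^{-5}).
\end{equation*}
Markov's inequality and the density bound give $w\{|f_I|>1/128\}=O(h^{-2})$. There are at most $63$ sets $I$. Thus, for large $h$, the set of those $y$ with $|f_I(y)|\leq1/128$ for all $I$ has $w$-measure at least $1/2$.

Fix such a $y$. By Fourier inversion, $(z_i)_{i\notin F}$ takes each of its values with $u(\cdot\mid A)$-probability at least $2^{|F|-6}(1-63/128)$, which is more than half of the uniform probability. The signs $z_i$, $i\in F$, are constant on $A$. For $|F|=0,1,2,3$, the proportion of the choices of the other signs that give $\sum z_i=0$ is at least $20/64$, $10/32$, $4/16$ and $1/8$, respectively. Hence $g(x,y)=0$ with conditional probability at least $1/16$, as required.
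\end{proof}

\begin{proposition}[The initial matrix]\label{prop:gadget}
Let $\gamma=1/256000$, let $h$ be sufficiently large, and put $\theta=\gamma/\log h$. There are integers $m\leq16h^2$ and $m\leq M\leq h^{500}$, and a doubly stochastic $M\times M$ matrix $G$, such that
\begin{enumerate}[label=(\roman*)]
\item $G=\alpha\beta$, where $\beta\colon\ell_1^M\to\ell_1^m$ and $\alpha\colon\ell_1^m\to\ell_1^M$ satisfy $\norm\alpha\leq1$ and $\norm\beta\leq6$;
\item $\kappa(G)\leq12Mh^{-3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Index the rows and columns by $\cX\times\cY$. Its cardinality $M$ satisfies $(2h)^6\leq M\leq(12h)^{486}\leq h^{500}$. The matrix
\begin{equation*}
    G\big((x,y'),(x',y)\big)=g(x,y)/M
\end{equation*}
is doubly stochastic.

Let $m=1+15h^2$. The first column of $\alpha$ is constantly $1/M$, and the first row of $\beta$ is constantly $1$. For $i<j$ and $a,a'\in[h]$, the corresponding column of $\alpha$ and row of $\beta$ are
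\begin{equation*}
    \frac{h^2}{M}\,\varepsilon_i\varepsilon_j\mathbf 1_{\{a_i=a,\ a_j=a'\}}
    \qquad\text{and}\qquad
    \frac{y_{i,a}\,y_{j,a'}}{3h^2}.
\end{equation*}
Then $G=\alpha\beta$, the columns of $\alpha$ have norm $1$, and those of $\beta$ have norm $1+15/3=6$. This proves (i).

For (ii), write $\kappa=\kappa(G)$, and choose $u$ and $w$ attaining the maximum in its definition. The sets $A=\{u>h^3/M\}$ and $B=\{w>h^3/M\}$ have at most $Mh^{-3}$ elements each.

Suppose that $\rho=u(A)\geq1/2$. Apply \eqref{eq:holder} to the rows in $A$, and the definition of $\kappa$ to the other rows, to obtain
\begin{equation*}
    \kappa^\theta\leq|A|^\theta\rho^{1-\theta}+\kappa^\theta(1-\rho)^{1-\theta}.
\end{equation*}
Put $\tau=|A|/\kappa$. Let $\xi$ be a random variable equal to $\tau/\rho$ with probability $\rho$, and to $1/(1-\rho)$ otherwise. The last inequality says that $\E\xi^\theta\geq1$. Since $\theta\leq1/2$, it follows that
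\begin{equation*}
    1\leq\E\xi^{1/2}=\sqrt{\tau\rho}+\sqrt{1-\rho}\leq\sqrt\tau+1/\sqrt2.
\end{equation*}
Hence $\tau\geq1/12$, which gives (ii). The case $w(B)\geq1/2$ is symmetric.

In the remaining case, condition $u$ on the complement of $A$ and $w$ on the complement of $B$. Lemma~\ref{lmm:zeros} applies to the $\cX$-marginal of the first measure and the $\cY$-marginal of the second. Hence $(u\otimes w)\{G=0\}\geq1/256$, and \eqref{eq:holder} gives
\begin{equation*}
    \kappa^\theta\leq M^\theta(1-1/256)^{1-\theta}\leq\exp(500\gamma-1/512)=1.
\end{equation*}
Thus $\kappa\leq1\leq12Mh^{-3}$.
\end{proof}

\section{Matrices on graphs of large girth}\label{sec:girth}

The powers of a matrix $H$ may have a much larger rectangle parameter than $H$ itself. The next result avoids this by moving to a new copy of $H$ after each step. It is essential that the loss depends neither on $H$ nor on $\theta$.

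\begin{proposition}[Control of powers]\label{prop:girth}
Let $0<\theta\leq1/6$, let $K\in\N$, and let $H$ be a doubly stochastic $d\times d$ matrix. There are an integer $L\leq4(2d)^{4K}$ and a permutation matrix $\Pi$ such that, for $T=\Pi(H\otimes I_L)$, every convex combination $S$ of $T,T^2,\dots,T^K$ satisfies
\begin{equation*}
    \kappa(S)\leq64K^3\kappa(H).
\end{equation*}
\end{proposition}

\begin{proof}
By Theorem~\ref{th:ES}, there is a $2d$-regular graph of girth greater than $4K$ on a vertex set $[L]$, where $L\leq4(2d)^{4K}$. Orient it along Euler circuits, so that every vertex has $d$ incoming and $d$ outgoing edges. Write $e^-$ and $e^+$ for the tail and the head of an edge $e$.

At each vertex, number the incoming edges and the outgoing edges from $1$ to $d$. This gives two bijections $e\mapsto(\inn e,e^+)$ and $f\mapsto(\out f,f^-)$ from the edge set onto $[d]\times[L]$. Define a matrix indexed by the edges by
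\begin{equation*}
    T(f,e)=\begin{cases}H(\out f,\inn e),&e^+=f^-,\\0,&\text{otherwise}.\end{cases}
\end{equation*}
Under the first bijection, $T$ has the form $\Pi(H\otimes I_L)$. In particular, it is doubly stochastic.

A subgraph with at most $4K$ edges is a forest, and a directed walk never backtracks. Hence there is at most one directed walk of length less than $K$ from one given vertex to another, and such a walk is a path. We allow length zero. Let $F$ be the set of pairs $(f,e)$ for which there is such a path $\pi(f,e)$ from $e^+$ to $f^-$. Then $S$ vanishes outside $F$, and $S(f,e)\leq T^{l+1}(f,e)$ if $\pi(f,e)$ has length $l$.

Fix probability vectors $u$ and $w$, and put $\mu=u\otimes w$. For $F'\subseteq F$, write
\begin{equation*}
    \Phi(F')=\sum_{(f,e)\in F'}S(f,e)^\theta(u_fw_e)^{1-\theta}.
\end{equation*}
Given a set $Z$ of vertices, let $F_Z$ consist of the pairs in $F$ whose path avoids $Z$. For $z\notin Z$, let $F_{Z,z}$ consist of the pairs in $F_Z$ whose path contains $z$.

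\smallskip
\emph{Step 1: paths through one vertex.} We claim that
\begin{equation}\label{eq:hub}
    \Phi(F_{Z,z})\leq\big(K^2\kappa(H)\big)^\theta\mu(F_{Z,z})^{1-\theta}.
\end{equation}
For $0\leq a<K$, let $J_a$ be the set of edges $e$ with a directed path of length $a$ from $e^+$ to $z$ that avoids $Z$. Let $J'_a$ be the set of edges $f$ with a directed path of length less than $K-a$ from $z$ to $f^-$ that avoids $Z$. Then $F_{Z,z}$ is the disjoint union of the $K$ rectangles $J'_a\times J_a$.

For $e\in J_a$, let $\hat e$ be the last edge of the walk formed by $e$ and its path to $z$, and put $y_e=T^a(\hat e,e)$. For $f\in J'_a$, let $\check f$ be the first edge of the walk formed by its path from $z$ and by $f$. Put $x_f=T^l(f,\check f)$, where $l$ is the length of that path. By uniqueness of paths,
\begin{equation*}
    S(f,e)\leq x_f\,H(\out\check f,\inn\hat e)\,y_e\qquad\big((f,e)\in J'_a\times J_a\big).
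\end{equation*}
Since $T$ is doubly stochastic, the numbers $y_e$ with a given $\hat e$ sum to at most $1$, and the numbers $x_f$ with a given $\check f$ sum to at most $K$.

Let $\bar u_i=u\{f\in J'_a:\out\check f=i\}$ and $\bar w_j=w\{e\in J_a:\inn\hat e=j\}$. By \eqref{eq:holder},
\begin{equation*}
    \Phi(J'_a\times J_a)\leq K^\theta\sum_{i,j}H(i,j)^\theta(\bar u_i\bar w_j)^{1-\theta}
    \leq\big(K\kappa(H)\big)^\theta\mu(J'_a\times J_a)^{1-\theta}.
\end{equation*}
Summing over $a$ and using \eqref{eq:holder} again gives \eqref{eq:hub}.

\smallskip
\emph{Step 2: finding a popular vertex.} We claim that, if $\delta=\mu(F_Z)>0$, then $\mu(F_{Z,z})\geq\delta^3/K$ for some $z\notin Z$.

Choose $(f,e)$ and $(f',e')$ independently according to $\mu$. By two applications of the Cauchy--Schwarz inequality, the probability that all four pairs $(f,e)$, $(f,e')$, $(f',e)$, $(f',e')$ lie in $F_Z$ is at least $\delta^4$. We may therefore fix $(f,e)\in F_Z$ for which this happens on a set of pairs $(f',e')$ of measure at least $\delta^3$.

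For each such pair, $\pi(f',e')$ meets $\pi(f,e)$. Indeed, the union of the four paths is a tree. If these two paths were disjoint, some edge of the tree would separate them. The directed paths $\pi(f',e)$ and $\pi(f,e')$ would then cross that edge in opposite directions, which is impossible. As $\pi(f,e)$ has at most $K$ vertices, one of them satisfies the claim.

\smallskip
\emph{Step 3: summation.} Start with $Z_0=\varnothing$. While $\delta_j=\mu(F_{Z_j})>0$, choose $z_j$ by Step~2 and put $Z_{j+1}=Z_j\cup\{z_j\}$. The sets $F_{Z_j,z_j}$ partition $F$ up to a $\mu$-null set, and their measures satisfy $\delta_j-\delta_{j+1}\geq\delta_j^3/K$. Hence
\begin{align*}
    \sum_j(\delta_j-\delta_{j+1})^{1-\theta}
    &\leq K^\theta\sum_j(\delta_j-\delta_{j+1})\delta_j^{-3\theta}\\
    &\leq K^\theta\int_0^1x^{-3\theta}\,dx=\frac{K^\theta}{1-3\theta}\leq(64K)^\theta,
\end{align*}
because $1-x\geq4^{-x}$ on $[0,1/2]$. By \eqref{eq:hub}, $\Phi(F)\leq(64K^3\kappa(H))^\theta$. Taking the maximum over $u$ and $w$ finishes the proof.
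\end{proof}

\section{Construction of the projections}\label{sec:chain}

\subsection{A projection associated with a chain of operators}

The constants in the next lemma do not depend on the length of the chain.

\begin{lemma}\label{lmm:chain}
Let $r\geq1$, let $E_0,\dots,E_r$ be finite-dimensional $\ell_1$-spaces, and let $R_t\colon E_t\to E_t$ satisfy $\norm{R_t}\leq2$. Suppose that, for $0\leq t<r$, there are operators $A_t\colon E_t\to E_{t+1}$ and $B_t\colon E_{t+1}\to E_t$ with $A_tB_t=I-R_{t+1}$ and
\begin{equation*}
    \norm{A_t}\leq1,\qquad\norm{B_t}\leq6,\qquad\norm{A_tR_t}\leq\frac1{54},\qquad\norm{R_tB_t}\leq\frac19.
\end{equation*}
Put $E=(\bigoplus_{t=0}^rE_t)_{\ell_1}$ and $E'=(\bigoplus_{t=1}^rE_t)_{\ell_1}$. Then there is a projection $P$ on $E$, with range $X$, such that
\begin{enumerate}[label=(\roman*)]
\item $\norm P\leq49$ and $\dim X=\dim E_0$;
\item there is an isomorphism $J\colon E\to X\oplus_1E'$ with $\norm J\leq54$ and $\norm{J^{-1}}\leq10$;
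\item the last diagonal block of $P$ satisfies $\norm{x-P_{r,r}x}\leq3\norm{R_rx}$ for all $x\in E_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $W\colon E\to E'$ and $U\colon E'\to E$ by
\begin{align*}
    (Wx)_t&=R_tx_t-(I+R_t)A_{t-1}x_{t-1}&&(1\leq t\leq r),\\
    (Uy)_t&=R_ty_t-B_ty_{t+1}&&(0\leq t\leq r),
\end{align*}
where terms containing $y_0$ or $y_{r+1}$ are omitted. Then $\norm W\leq5$ and $\norm U\leq8$. Since $R_t^2+(I+R_t)(I-R_t)=I$, we have
\begin{equation*}
    (WUy)_t=y_t-R_tB_ty_{t+1}-(I+R_t)A_{t-1}R_{t-1}y_{t-1}.
\end{equation*}
Thus $\norm{WU-I}\leq1/9+3/54=1/6$, and $V=(WU)^{-1}$ exists and has norm at most $6/5$.

The operator $P=I-UVW$ is a projection onto $X=\ker W$, of norm at most $1+48$. As $W$ is surjective, $\dim X=\dim E_0$. This proves (i). The map $Jx=(Px,Wx)$ has inverse $(x,y)\mapsto x+UVy$, which gives (ii).

Finally, $W$ acts on $E_r$ as $R_r$, and $(Uy)_r=R_ry_r$. Hence $I-P_{r,r}=R_rV_{r,r}R_r$, and (iii) follows.
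\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop:iteration}
There are absolute integers $h_0\geq256$ and $b\geq2$ with the following property. For all integers $h\geq h_0$ and $r\geq1$, there is $d\leq h^{b^r}$ such that, for every $s\in\N$, some space $X$ of dimension $sd$ satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item $X$ is the range of a projection as in Lemma~\ref{lmm:chain}.
\item If $I_X$ factors through $\ell_1^k$ with constant $C$, then
\begin{equation*}
    98C\geq\left(\frac{h^{r/2}\,sd}{k}\right)^{\gamma/\log h}.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\theta$, $m$, $M$ and $G=\alpha\beta$ from Proposition~\ref{prop:gadget}. Put $K=216$ and
\begin{equation*}
    \varphi(z)=\frac{z+z^2+\dots+z^{108}}{108}.
\end{equation*}
For every contraction $T$ we have $\norm{(I-T)\varphi(T)}\leq1/54$, and $\varphi(T)^2$ is a convex combination of $T,\dots,T^K$.

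We define doubly stochastic $q_t\times q_t$ matrices $T_t$ recursively, and write $S_t=\varphi(T_t)^2$. Let $q_0=1$ and $T_0=I_1$. Given $T_t$, apply Proposition~\ref{prop:girth} to $H=S_t\otimes G$, obtaining
\begin{equation*}
    T_{t+1}=\Pi_t(S_t\otimes G\otimes I_{L_t}),\qquad q_{t+1}=q_tML_t.
\end{equation*}
By Lemma~\ref{lmm:tensor}, $\kappa(S_0)=1$ and $\kappa(S_{t+1})\leq64K^3\kappa(G)\kappa(S_t)$. Therefore
\begin{equation}\label{eq:kappa-r}
    \kappa(S_r)\leq(768K^3Mh^{-3})^r.
\end{equation}
Since $L_t\leq4(2q_tM)^{864}$, we have $q_{t+1}\leq(q_tM)^{2000}$. As $M\leq h^{500}$, induction gives $q_t\leq h^{b^t}$ with $b=2\cdot10^6$. Set
\begin{equation*}
    d=m^rL_0\cdots L_{r-1}=(m/M)^rq_r\leq h^{b^r}.
\end{equation*}

Let $\nu_r=s$, and let $\nu_t=mL_t\nu_{t+1}$ for $0\leq t<r$. Define $E_t=\ell_1^{q_t\nu_t}$ and
\begin{align*}
    R_t&=(I-T_t)\otimes I_{\nu_t},\\
    A_t&=\big(\Pi_t(\varphi(T_t)\otimes\alpha\otimes I_{L_t})\big)\otimes I_{\nu_{t+1}},\\
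    B_t&=\varphi(T_t)\otimes\beta\otimes I_{L_t}\otimes I_{\nu_{t+1}}.
\end{align*}
Then $A_tB_t=T_{t+1}\otimes I_{\nu_{t+1}}=I-R_{t+1}$. The norm conditions of Lemma~\ref{lmm:chain} follow from $\norm\alpha\leq1$, $\norm\beta\leq6$ and the choice of $\varphi$. Let $P$ and $X$ be given by that lemma. We have $\dim X=\nu_0=sd$.

The matrix $S=S_r\otimes I_s$ acts on $E_r$ and is doubly stochastic of size $N=q_rs$. By Lemma~\ref{lmm:tensor}, \eqref{eq:kappa-r} and $m\leq16h^2$,
\begin{equation*}
    \frac{N}{\kappa(S)}\geq\frac{sd\,(M/m)^r}{(768K^3Mh^{-3})^r}\geq sd\left(\frac{h}{12288K^3}\right)^r\geq h^{r/2}sd,
\end{equation*}
provided that $h_0$ is large enough. Moreover, Lemma~\ref{lmm:chain}(iii) gives
\begin{equation*}
    \norm{S-P_{r,r}S}\leq3\norm{R_rS}\leq1/18.
\end{equation*}
The operator $P_{r,r}S$ factors through $X$ with constant $49$. If $I_X$ factors through $\ell_1^k$ with constant $C$, then $P_{r,r}S$ does so with constant $49C$, and Lemma~\ref{lmm:obstruction} gives (ii).
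\end{proof}

\section{Selection of norming coordinates}\label{sec:sampling}

We turn to the upper bound, which uses the familiar method of random sampling after a change of density; see \cite{JS}.

Let $w\in\ell_1^N$ be non-negative, let $R\geq1$, and put $p_i=\min(1,Rw_i)$. Let $\sigma_1,\dots,\sigma_N$ be independent, where $\sigma_i=1/p_i$ with probability $p_i$ and $\sigma_i=0$ otherwise. Suppose that the scalars $a_i$ satisfy $|a_i|\leq Bw_i$ and $\sum|a_i|\leq B$. The variables $(\sigma_i-1)a_i$ are then centred, are bounded by $B/R$, and have total variance at most $B^2/R$. Bernstein's inequality, applied to the real and imaginary parts, gives
\begin{equation}\label{eq:bernstein}
    \mathbb P\Big\{\Big|\sum_i(\sigma_i-1)a_i\Big|>\varepsilon B\Big\}\leq4e^{-\varepsilon^2R/8}\qquad(0<\varepsilon\leq1).
\end{equation}

\begin{proposition}\label{prop:sampling}
Let $Y$ be an $n$-dimensional $\lambda$-complemented subspace of $\ell_\infty^N$, and let $t\in\N$. There is $\Gamma\subseteq[N]$ such that
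\begin{equation*}
    |\Gamma|\leq C\,t\lambda^2n(4\lambda n)^{2/t}\log(2N),
\end{equation*}
where $C$ is absolute, and $\norm y\leq2(3\lambda)^t\max_{i\in\Gamma}|y_i|$ for all $y\in Y$.
\end{proposition}

\begin{proof}
Let $P\colon\ell_1^N\to\ell_1^N$ be the adjoint of a projection onto $Y$ of norm at most $\lambda$, and let $X$ be the range of $P$. Let $v$ be the sum of the absolute values of the vectors in an Auerbach basis of $X$. Then $\norm v=n$, and $|x|\leq\norm xv$ for $x\in X$. The vector $w=\sum_{j\geq0}(2\lambda)^{-j}|P|^jv$ satisfies
\begin{equation*}
    \norm w\leq2n,\qquad|P|w\leq2\lambda w,\qquad|x|\leq\norm xw\quad(x\in X).
\end{equation*}
Put $\eta=(4\lambda n)^{-1/t}$, $\varepsilon=\eta/(2\lambda)$ and $R=8\varepsilon^{-2}\log(32N^2)$.

Starting with $Z_0=P$, we construct diagonal matrices $D_s$, each with at most $4Rn$ non-zero entries, and matrices $Z_{s+1}=P(I-D_s)Z_s$, such that
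\begin{equation}\label{eq:induction}
    |Z_s(i,j)|\leq\lambda\eta^sw_i\qquad\text{and}\qquad\norm{D_sZ_s}\leq2\norm{Z_s}.
\end{equation}
The first inequality holds for $s=0$. Suppose that it holds for $s$, and let $D_s$ have the random diagonal $(\sigma_i)$. We apply \eqref{eq:bernstein} to two families of scalars:
\begin{itemize}
\item for each $(l,j)$, to $a_i=P(l,i)Z_s(i,j)$, with $B=2\lambda^2\eta^sw_l$;
\item for each $j$, to $a_i=|Z_s(i,j)|$, with $B=\norm{Z_s}$.
\end{itemize}
The first choice is admissible because $|P(l,i)|\leq\lambda w_l$ and $|P|w\leq2\lambda w$. The second is admissible because the columns of $Z_s$ belong to $X$.

With probability at least $3/4$, all these deviations are at most $\varepsilon B$. In that event, the first inequality in \eqref{eq:induction} holds for $s+1$ and the second holds for $s$. With probability at least $1/2$, the matrix $D_s$ has at most $4Rn$ non-zero entries. Hence a suitable $D_s$ exists.

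It follows that $\norm{Z_s}\leq\lambda(3\lambda)^s$ and $\norm{Z_t}\leq2n\lambda\eta^t=1/2$. Let $\Gamma$ be the union of the supports of the diagonals of $D_0,\dots,D_{t-1}$, so that $|\Gamma|\leq4Rnt$. For $y\in Y$ we have $\langle y,Px\rangle=\langle y,x\rangle$ for all $x$, and therefore
\begin{equation*}
    y_j=\langle y,Z_0e_j\rangle=\langle y,Z_te_j\rangle+\sum_{s=0}^{t-1}\langle y,D_sZ_se_j\rangle.
\end{equation*}
Consequently, $|y_j|\leq\norm y/2+(3\lambda)^t\max_{i\in\Gamma}|y_i|$ for every $j$.
\end{proof}

\section{Proof of main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $h_0$ and $b$ be as in Proposition~\ref{prop:iteration}. Put $h_r=\lfloor n^{1/(2b^r)}\rfloor$, and let $\mathcal R$ be the finite, possibly empty, set of integers $r\geq9$ with $h_r\geq h_0$.

For $r\in\mathcal R$, Proposition~\ref{prop:iteration}, applied to $h_r$ and $r$, provides an integer $d_r$. Both $d_r$ and $2^r$ are at most $h_r^{b^r}\leq\sqrt n$, so $s_r=\lfloor2^{-r}n/d_r\rfloor\geq1$. Let $X^{(r)}$ be the space corresponding to $s=s_r$. Its dimension lies between $2^{-r-1}n$ and $2^{-r}n$.

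Let $X_n$ be the $\ell_1$-sum of the spaces $X^{(r)}$, $r\in\mathcal R$, and of an $\ell_1$-space chosen so that $\dim X_n=n$. Set $Y_n=X_n^*$. Taking direct sums in Lemma~\ref{lmm:chain}, we see that $X_n$ is $49$-complemented in some $\ell_1^{n+m}$, and that $X_n\oplus_1\ell_1^m$ is $540$-isomorphic to $\ell_1^{n+m}$. By duality, $\lambda(Y_n)\leq49$ and the last assertion of the theorem holds.

Suppose that $Y_n$ embeds into $\ell_\infty^k$ with distortion $D$. Extending the inverse of the embedding to $\ell_\infty^k$ and taking adjoints, we find that $I_{X_n}$ factors through $\ell_1^k$ with constant $49D$. The same is then true for the identity of each $X^{(r)}$.

Write $\Lambda=\log n/\log(2k/n)$, and let $r$ be the largest integer such that
\begin{equation*}
    b^r\leq\frac{\Lambda}{2\log_2h_0}.
\end{equation*}
If $r<9$, then $\Lambda$ is bounded by an absolute constant, and the desired estimate follows from $D\geq1$ when $c$ is small enough.

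Assume that $r\geq9$. Then $n^{1/(2b^r)}\geq(2k/n)^{\log_2h_0}\geq\max(h_0,2k/n)$. Hence $r\in\mathcal R$ and $h_r\geq k/n$. Since $h_r\geq256$,
\begin{equation*}
    \frac{h_r^{r/2}\dim X^{(r)}}{k}\geq2^{-r-1}h_r^{r/2-1}\geq h_r^{3r/8-9/8}\geq h_r^{r/4}.
\end{equation*}
Proposition~\ref{prop:iteration} and the maximality of $r$ now give
\begin{equation*}
    98\cdot49D\geq e^{\gamma r/4}\geq\left(\frac{\Lambda}{2b\log_2h_0}\right)^{\gamma/(4\log b)}.
\end{equation*}
This yields $D\geq c\Lambda^c$ for an absolute constant $c>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
A $1/2$-net in the dual unit sphere gives an embedding of $Y$ into $\ell_\infty^N$ with distortion at most $2$, where $N\leq25^n$. Its image is $2\lambda$-complemented. Proposition~\ref{prop:sampling} with $t=1$ then gives an embedding of $Y$ into $\ell_\infty^{N_1}$ with distortion at most $24\lambda$, where $N_1=O(\lambda^4n^4)$.

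The new image is $24\lambda^2$-complemented. Apply Proposition~\ref{prop:sampling} to it, with $t=\lceil3/\delta\rceil$. The resulting embedding uses $O_{\lambda,\delta}(n^{1+2\delta/3}\log n)$ coordinates, which is at most $n^{1+\delta}$ for large $n$. Its distortion is at most $48\lambda(72\lambda^2)^t\leq(2\lambda)^{C/\delta}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (a) is the case $k=n$ of Theorem~\ref{th:lower}. For (b), take the spaces $X_n$ constructed in its proof. If $I_{X_n}$ factors through $\ell_1^{k_n}$ with constant $C_n$, then $k_n\geq n$ and $Y_n$ embeds into $\ell_\infty^{k_n}$ with distortion at most $C_n$. When $k_n=n^{1+o(1)}$, the ratio $\log n/\log(2k_n/n)$ tends to infinity, and hence so does $C_n$.
\end{proof}

\begin{remark}
Fix $\lambda\geq49$, and let $D(\delta)$ be the infimum of the distortions with which all $n$-dimensional spaces with $\lambda(Y)\leq\lambda$ embed into cubes of dimension at most $n^{1+\delta}$, for all large $n$. We have proved that
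\begin{equation*}
    c\,\delta^{-c}\leq D(\delta)\leq(2\lambda)^{C/\delta}\qquad(0<\delta\leq1).
\end{equation*}
We do not know the true rate at which $D(\delta)$ grows as $\delta\to0$.
\end{remark}

\begin{remark}
The projections of Lemma~\ref{lmm:chain} have kernels uniformly isomorphic to $\ell_1$-spaces. Our examples therefore leave open the local version of primariness: if $P$ is a projection on $\ell_\infty^N$, must its range or its kernel be within distance $f(\norm P)$ of a cube, for some function $f$ independent of $N$?
\end{remark}

\end{document}
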